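\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theorembodyfont{\rmfamily}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\paragraph{Proof}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fa}{\mathfrak a}
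\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\wS}{\widetilde S}
\newcommand{\Ybar}{\overline Y}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}

\title{Flops, formal neighbourhoods and the cone conjecture\\ for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper, we prove Morrison's cone conjecture for a wide class of Calabi--Yau threefolds, and deduce that repeatedly flopping such a threefold leads to only finitely many isomorphism classes. By a Calabi--Yau threefold we mean a smooth, simply connected complex projective threefold $X$ with trivial canonical bundle. Its movable cone is divided into chambers, the nef cones of its minimal models. Adjacent models differ by a flop, and there may be infinitely many chambers. We write $\Mov^+(X)$ and $\Nef^+(X)$ for the convex hulls of the rational points in the closed movable and nef cones.

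\begin{thm}\label{main}
Let $X$ be a Calabi--Yau threefold with Euler number $e(X)\ne0$. Suppose that the Yukawa coupling $\Sym^3H^1(T)\to\C$ is nonzero for some deformation of $X$. Then:
\begin{enumerate}
\item[(a)] $\Bir(X)$ acts on $\Mov^+(X)$ with a rational polyhedral fundamental domain;
\item[(b)] $X$ has only finitely many minimal models up to isomorphism;
\item[(c)] $\Aut(X)$ acts on $\Nef^+(X)$ with a rational polyhedral fundamental domain.
\end{enumerate}
\end{thm}

The condition on the Yukawa coupling holds, for instance, when the family of $X$ has a large complex structure limit. It serves only to provide a reduction modulo $p$ which is not uniruled, and we prove the theorem under this weaker hypothesis, stated as (N) in \S\ref{sec2}. Hypothesis (N) also makes sense for rigid threefolds. We prove nothing for $e(X)=0$.

Statements (a) and (c) were conjectured for all Calabi--Yau manifolds by Morrison \cite{Mor}, on the basis of mirror symmetry. Kawamata \cite{Kaw} formulated a relative version, and proved finiteness of minimal models for threefolds over a base of positive dimension. In the absolute case, the nef cone is locally rational polyhedral inside the big cone \cite{W1,Kaw}, and Szendr\H oi \cite{Sz} showed that only finitely many minimal models have a polarization of given degree. The conjecture has been verified for particular families, as in \cite{GM,CO}, and its movable form for Picard number two when $\Bir(X)$ is infinite \cite{LP}. Lutz \cite{Lu} has shown that, for threefolds, it is invariant under deformation. The recent paper \cite{RC} treats rationally connected Calabi--Yau pairs. Theorem~\ref{main} assumes no fibration, degeneration, automorphism or bound on the Picard number.

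The main point is a systolic inequality (Theorem~\ref{systolic}). On every minimal model of the reduction of $X$, every ample class of volume one has bounded degree on some nonzero pseudoeffective integral class. We suppose that this fails. In \S\ref{sec3} we show that $c_2\cdot\om$ is then bounded above and below for the offending classes $\om$. By Wilson's formula \cite{W2} for the change in $c_2$ under a flop, there must be many flops nearby, and the flopping curves have bounded degree. In \S\ref{sec4} we use the fact that, over a finite field, such curves have only finitely many infinitesimal neighbourhoods of each order. Comparing two models which share a neighbourhood shows that no subscheme of it has negative Euler characteristic. In \S\ref{sec5} we pass to a limit, which is an infinite sequence of flops of one finite configuration of curves, and in \S\ref{sec6} we show that no such sequence exists. Theorem~\ref{main} is deduced in \S\ref{sec7}.

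We borrow Koll\'ar's construction of flops \cite{Ko}, the elementary transformations of families used in \cite{W2,Lu}, the Frobenius roots of ideals from \cite{BMS}, and Looijenga's reduction theory \cite{Lo}. The auxiliary section on a product in \S\ref{sec4} is modelled on those of Diophantine approximation.

\section{Flops and reduction modulo $p$}\label{sec2}

We consider the following hypothesis.
\begin{enumerate}
\item[(N)] Some deformation of $X$ has a model over a finitely generated ring $R\subset\C$ whose fibres over a Zariski dense set of closed points of $\Spec R$ are not uniruled.
\end{enumerate}

\begin{lem}
If the Yukawa coupling is nonzero for some deformation of $X$, then {\rm(N)} holds.
\end{lem}

\begin{pf}
The argument is in the spirit of \cite{Og}. Take an algebraic family of deformations of $X$ over a smooth connected base, with surjective Kodaira--Spencer map. By \cite{De}, $H^3$ is a sum of irreducible complex variations of Hodge structure. One of them, $V$ say, contains $F^3$, and hence $F^2$. The intersection form on $V$ is nonzero by hypothesis, and therefore nondegenerate. As $V^\perp\subset F^2\subset V$, we have $V=H^3$. So the derivatives of a holomorphic $3$-form generically span $H^3$, and they continue to do so modulo almost all primes $p$.

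In characteristic $p$, the top step of the conjugate filtration is a horizontal subbundle of corank one. It contains the $3$-form exactly where the Cartier operator kills that form. So the general fibre is weakly ordinary, and by \cite{PZ} it is not uniruled.
\end{pf}

From now on we assume (N) and $e(X)\ne0$. Since (a) is invariant under deformation \cite{Lu}, we may replace $X$ by the deformation in (N) when proving it. Choose a sufficiently general closed point as in (N), and lift it to an embedding of $R$ in the Witt vectors $W=W(\F_q)$. We obtain a smooth projective $W$-scheme with geometric generic fibre $X$. Its special fibre $X_0$ has trivial canonical bundle and is not uniruled. We may also assume that $p>10$, that $H^1(\Oh_{X_0})=H^2(\Oh_{X_0})=0$, and that $\Sym^r\Om_{X_0}$ is stable for $r\le10$. The last condition is open, and holds on $X$ because the holonomy is $SU(3)$. We work over $k=\overline\F_p$, but enlarge $q$ so that all line bundles on $X_0$, and hence all its minimal models, are defined over $\F_q$.

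We use the following known results.
\begin{enumerate}
\item[(i)] The minimal model program for klt threefolds holds in characteristic $p>5$, including the base point free theorem and finiteness of models for big boundaries \cite{HX,Bi,BW}. In particular, the big part of the movable cone of $X_0$ has the usual locally finite chamber decomposition.
\item[(ii)] A crepant birational contraction $f$ of a smooth threefold has $R^jf_*\Oh=0$ for $j>0$ \cite{BK}.
\item[(iii)] On a smooth threefold with trivial canonical bundle which is not uniruled, $\Om$ is strongly semistable for every polarization \cite{La}. Its tensor and symmetric powers are therefore semistable.
\end{enumerate}

\begin{lem}\label{double}
Let $f\colon Y\to\Ybar$ be a projective birational contraction of a regular threefold with trivial canonical bundle. Suppose that the fibres have dimension at most one and that $R^1f_*\Oh_Y=0$. Then the singular points of $\Ybar$ are hypersurface double points.
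\end{lem}

\begin{pf}
By duality $\Ybar$ is Gorenstein. Let $\fm$ be a closed point, of multiplicity $\mu$. Write $\sum m_iE_i$ for the exceptional divisor of its normalized blowup, and $a_i$ for the discrepancy of $E_i$. We have $a_i>0$, since the centre of $E_i$ on $Y$ has codimension at least two.

Two generic elements of $\fm$ cut out a Gorenstein curve $\Gamma$. By adjunction, its conductor has exponent $2m_i-a_i$ at the points on $E_i$. Hence $2\delta(\Gamma)<2\mu$. But $\delta\ge\mu-1$, with equality only when $\fm\Oh_\Gamma$ is an ideal of the normalization. In that case this ideal is the conductor (unless $\Gamma$ is regular), so that $\delta\le1$ and $\mu\le2$.
\end{pf}

A double point $z^2=g$ has an involution which acts as $-1$ on the local class group. The flop of a small contraction is obtained locally by composing with this involution \cite{Ko}, and so is again smooth. The same construction applies over $W$.

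A \emph{good model} is a smooth projective $W$-scheme $\cY$ with trivial canonical bundle, whose generic fibre is a minimal model of $X$, and whose special fibre $Y$ is birational to $X_0$ and has $H^1(\Oh_Y)=H^2(\Oh_Y)=0$. The N\'eron--Severi lattices of the two fibres are then identified.

\begin{lem}\label{good}
Every flop of the special fibre of a good model extends to a flop of good models. Every big movable integral class $D$ on $X$ is nef on some good model.
\end{lem}

\begin{pf}
By (ii), any extremal birational contraction of $Y$ extends to $\cY$. Suppose it is not divisorial on the generic fibre. Then it cannot contract a surface $E\subset Y$ to a point. Indeed, a supporting divisor $H$ would satisfy $H\cdot E\equiv0$, contradicting the Hodge index and Lefschetz theorems on the generic fibre. So Lemma~\ref{double} applies, and we may flop $\cY$ to a good model $\cY'$. This gives the first claim.

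If a surface $E\subset Y$ is contracted to a curve, the flop is an elementary transformation. The two restrictions of a divisor agree away from $E$. If $D$ is negative on the contracted curves before the flop, it is positive afterwards, and so $D|_{Y'}=D|_Y-aE$ for an integer $a>0$.

Now $D$ is big on every special fibre. Choose the good model so as to minimize the degree of $D|_Y$ with respect to a fixed polarization of $X_0$, and run the $D$-minimal model program on $Y$. No step is divisorial on the generic fibre, since $D$ is movable there. No step is an elementary transformation, by minimality. So the program consists of flops.
\end{pf}

In particular every minimal model of $X_0$ is smooth and lifts. We may therefore apply Wilson's formula \cite[(2.1.2)]{W2} to a flop $Y\dashrightarrow Y'$ of such models:
\begin{equation}\label{wilson}
c_2(Y')\cdot D=c_2(Y)\cdot D+2(D\cdot\eta)\sum_{d>0}n_dd .
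\end{equation}
Here $\eta$ is the primitive contracted class, and the $n_d\ge0$ are the Gromov--Witten numbers of the lifted contraction. A flopping curve $B\subset Y$ is a smooth rational curve which does not move, and $\chi(N_B)=0$. It therefore persists in every deformation, and its class is $d\eta$ for some $d$ with $n_d>0$.

\begin{lem}\label{dual}
Let $\gamma$ be a linear form which is positive on all nonzero pseudoeffective classes of $X_0$, and let $\om$ maximize the volume on $\{\gamma=1\}$. Then $\om$ is nef and big on some minimal model, and on that model $\om^2=(\om^3)\gamma$.
\end{lem}

\begin{pf}
Removing a fixed part preserves the volume and decreases $\gamma$, so $\om$ is movable. Siu's inequality gives $\vol(\om+sN)\ge\om^3+3s\,\om^2\cdot N-O(s^2)$. Hence $\om^2\cdot N=0$ whenever $\gamma(N)=0$.
\end{pf}

For $\om$ nef and big on a minimal model of $X_0$, we put
\[
\sys(\om)=\inf_N\ \om^2\cdot N/(\om^3)^{2/3},
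\]
where $N$ runs over the nonzero pseudoeffective integral classes.

\begin{thm}\label{systolic}
The function $\sys$ is bounded, uniformly over all minimal models of $X_0$.
\end{thm}

It is enough to consider ample classes. The proof occupies \S\S\ref{sec3}--\ref{sec6}.

\section{The cotangent bundle and rational curves}\label{sec3}

Let $\cF$ be a coherent sheaf and $B$ a complete integral curve. Consider finite maps $B'\to B$ from smooth curves, together with nonzero maps from the pullback of $\cF$ to a line bundle $L$ on $B'$. We let $\nu_B(\cF)$ be the infimum of $\deg L/\deg(B'/B)$. This number does not decrease on passing to a quotient. It is superadditive for tensor products, and on an extension it is at least the smaller of the two values.

Let $Q=p^e$, and let $F^e$ be the iterated Frobenius of a smooth $n$-fold with trivial canonical bundle. The powers of the ideal of the diagonal filter $F^{e*}F^e_*\cF$ by quotients of $\cF\otimes\Sym^a\Om$, with $a\le n(Q-1)$. Hence
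\begin{equation}\label{push}
\nu_B(F^e_*\cF)\ge\nu_B(\cF)/Q+n\,\nu_B(\Om).
\end{equation}

For an ideal $\cJ$, the \emph{root} $\cJ^{[1/Q]}$ is the image of $F^e_*\cJ$ under the trace $F^e_*\Oh\to\Oh$. It is the smallest ideal whose Frobenius power $(\cdot)^{[Q]}$ contains $\cJ$ \cite{BMS}. We have
\begin{equation}\label{roots}
(\cI^{[Q]}\cJ)^{[1/Q]}=\cI\,\cJ^{[1/Q]},\qquad\overline{\cJ^{nQ}}\subset\cJ^{[Q]},
\end{equation}
the second by the Brian\c con--Skoda theorem. If $\cJ$ has order $l$ along a subvariety of codimension $c$, its root has order in $(l/Q-c,\,l/Q]$. For a section $\sigma$ of a line bundle $L$, the root of $(\sigma)$ is a quotient of $F^e_*L^{-1}=(F^e_*L)^*$. It lies in an ideal $I_Z$ exactly when $\sigma$, viewed as a section of $F^e_*L$, vanishes on $Z$.

In this section, $Y$ is a minimal model of $X_0$ and $\om$ is an ample class with $\om^3=1$. We may take $\om$ to be proportional to a line bundle, and we round large multiples of it without comment. The letter $\ka$ denotes positive constants which do not depend on $(Y,\om)$. If $L\equiv Qt\om$ and $\cE=F^e_*L^{-1}$, the above filtration and (iii) give
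\begin{equation}\label{slope}
c_1(\cP)\cdot\om^2\ge-jt\rk\cP
\end{equation}
for any torsion free quotient $\cP$ of a sum of copies of $\cE^{\otimes j}$.

\begin{prop}\label{cot}
Suppose that $\sys(\om)>5000$. For some $r\in\{8,9,10\}$ there is a subsheaf $\cK\subset\Sym^r\Om_Y$, equal to $\Sym^r\Om_Y$ in codimension one, such that
\[
\nu_B(\cK)\ge-66\,\om\cdot B+6\nu_B(\Om)
\]
for all curves $B$. Moreover $\nu_B(\Om)\ge-33\,\om\cdot B$ for all but finitely many $B$.
\end{prop}

\begin{pf}
On the generic fibre of a good model, all the $\Sym^m\Om$ are semistable of degree zero on a general complete intersection curve. Restricting to this curve gives
\[
h^0(\Sym^m\Om(2n\om))\le\tbinom{m+2}2\bigl(8n^3/6+O(n^2)\bigr).
\]
The sum over $m<n/3$ is smaller than $h^0(n\om)^2\sim n^6/36$. So there is a section of $n\om\boxtimes n\om$ vanishing to order at least $n/3$ on the diagonal $\Delta$. We specialize it to $Y\times Y$. For large $Q$, some power $\sigma$ of it has order in $[10Q,11Q)$ along $\Delta$. It is a section of $L\boxtimes L$, where $L\equiv Qt\om$ and $t\le33$.

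The root of $(\sigma)$ has order $r\in\{8,9,10\}$ along $\Delta$. Let $\cK$ be its image in $I_\Delta^r/I_\Delta^{r+1}=\Sym^r\Om$. This is a nonzero quotient of $\cE\otimes\cE$, so (\ref{push}) gives the stated inequality.

The sheaf $\Sym^r\Om$ is semistable on every minimal model, so $-c_1(\cK)$ is pseudoeffective by Lemma~\ref{dual}. Its degree is at most $66^2$ by (\ref{slope}), and therefore $c_1(\cK)=0$. Stability on $X_0$ now shows that $\cK=\Sym^r\Om$ in codimension one. For a curve $B$ outside the locus where they differ, we have $r\nu_B(\Om)\ge\nu_B(\cK)$, and the last claim follows.
\end{pf}

\begin{rem}\label{stages}
We may take the root in two stages. For $Q_1=p^{e_1}\le Q$, put $\cJ_1=(\sigma)^{[Q_1/Q]}$, taken modulo $(I_\Delta^{r+1})^{[Q_1]}$. Then $\cK$ is a quotient of $F^{e_1}_*\cJ_1$, and $\nu_B(\cJ_1)\ge-66Q_1\,\om\cdot B+6\nu_B(\Om)$ for curves $B\subset\Delta$.
\end{rem}

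We assume $\sys(\om)>5000$ for the rest of this section. The next result is the only place where we use $e(X)\neq0$.

\begin{prop}\label{c2}
We have $\ka^{-1}\le c_2(Y)\cdot\om\le\ka$.
\end{prop}

\begin{pf}
We work on the generic fibre. Let $H\equiv N\om$ be sufficiently ample, and $S\in|H|$ general. By Proposition~\ref{cot}, both $\Om$ and $T=\bigwedge^2\Om$ become nef on $S$ when twisted by $66\om$. Positivity of the second Segre number gives the upper bound.

Let $\cG$ be whichever of $T$ and $\Om$ has $c_3=|e(X)|$, and put $\cF=\Sym^m\cG$. Then
\[
|e(X)|\,m^5/120+O(m^4)=\chi(\cF)\le h^2(\cF)\le\sum_{l\ge1}h^1(S,\cF(lH)).
\]
For large $m$, the terms with $l>67m/N$ vanish. For the others, restriction to a general curve gives $h^0\le\rk\cF\cdot l^2H^3/2+O(m^3)$ and $h^2=O(m^2)$. By Riemann--Roch on $S$, we get $h^1\le m^4\,c_2\cdot H/24+O(m^3)$. Hence $|e(X)|\le335\,c_2\cdot\om$.
\end{pf}

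Let $\pi\colon\bP=\PP(\Om_Y)\to Y$ have tautological class $\zeta$, and put $\xi=\zeta+100\om$. Then $\xi$ is ample over a general very ample surface $S$. If $D$ is $Y$ itself or a prime divisor on $Y$, we have
\begin{equation}\label{volume}
\vol(\xi|_{\pi^{-1}D})\le\ka\,\om^{\dim D}\cdot D .
\end{equation}
To see this, restrict to successive hyperplane sections of $D$. On the resulting curve $B$, the slopes of $\Om$ lie between $-33\,\om\cdot B$ and $66\,\om\cdot B$.

\begin{lem}\label{thick}
Let $\Si\subset\bP$ be a one dimensional subscheme on which $\cK$ vanishes, with $\chi(\Oh_\Si)\le-\zeta\cdot\Si$. Suppose that $I_\Si(r'\zeta)$ is $\pi$-generated for some $r'\ge r$. If $\Si$ is finite over $Y$, we require this only outside a finite subset of $Y$. Then
\[
-\zeta\cdot\Si\le200\,\om\cdot\Si+\ka(r').
\]
\end{lem}

\begin{pf}
Let $E$ be the exceptional divisor of the normalized blowup of $\pi^{-1}S$ in the finite scheme $\Si\cap\pi^{-1}S$. Then $\xi-E/r'$ is nef. On curves in the fibres of $\pi$ this holds by hypothesis. On the other curves it follows from Proposition~\ref{cot}, since $\cK$ maps nontrivially to $\Oh(r\zeta-E)$.

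Put $\theta=1/(5r')$ and $m=Q/\theta$, with $Q$ large. By Fujita vanishing and (\ref{roots}), the sheaf $I_\Si^{[Q]}(m\xi+lS)$ has no higher cohomology on $\pi^{-1}S$ for any $l\ge0$. So its cohomology on $\bP$ in degrees $\ge2$ is independent of $l$. It vanishes for large $l$, because our hypotheses give $R^2\pi_*=0$. Hence $\chi(I_\Si^{[Q]}(m\xi))\le\ka m^5$ by (\ref{volume}).

Put $a=-\zeta\cdot\Si$, which we may assume positive. Since $K_{\bP}=-3\zeta$, Riemann--Roch gives
\[
\chi\bigl(\Oh/I_\Si^{[Q]}(m\xi)\bigr)=Q^4m\,\xi\cdot\Si+Q^5\bigl(\chi(\Oh_\Si)+\tfrac32a\bigr)+O(Q^4).
\]
Also $\xi^5\ge-\ka$ by Proposition~\ref{c2}. Thus $\theta^4(a-100\,\om\cdot\Si)-\frac52\theta^5a\le\ka$.
\end{pf}

\begin{cor}\label{rational}
\begin{enumerate}
\item[(a)] Every rational curve $B\subset Y$ has $\nu_B(\Om)\ge-\ka(1+\om\cdot B)$.
\item[(b)] There are at most $\ka$ rational curves with $\om\cdot B\le10^{-3}$.
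\item[(c)] If such a curve is smooth, then $\mult_BD\le\ka t$ for every effective $D\equiv t\om$.
\end{enumerate}
\end{cor}

\begin{pf}
On the normalization of $B$, the bundle $\Om$ has a quotient $\Oh(-a)$ with $a=-\nu_B(\Om)\ge2$. This lifts $B$ to a curve $\Si\subset\bP$. If $a>33\,\om\cdot B$, then $\nu_B(\cK)>-ra$, and so $\cK$ vanishes on $\Si$. Applying Lemma~\ref{thick} to one such lift gives (a), and applying it to a union of them gives (b).

For (c), blow up $\Si$ in $\bP$, with exceptional divisor $E$. Put $\beta=\xi-\theta E$ with $\theta=1/20$. The normal bundle of $\Si$ has degree $-3a-2$, so
\[
\beta^4\cdot E=4\theta^3(100\,\om\cdot B-a)+\theta^4(3a+2)\le-\theta^3 .
\]
As above, $\beta$ is ample over $S$ and relatively ample over $Y$. So on the strict transform of $\pi^{-1}D'$, for a prime divisor $D'$, its large multiples have no cohomology in degrees $\ge2$. The top self-intersection of $\beta$ there is at most its volume, which is at most $\ka\,\om^2\cdot D'$ by (\ref{volume}). Summing over the components of $D$ gives $\beta^4\cdot(t\om-(\mult_BD)E)\le\ka t$. Since $\beta^4\cdot\om\ge0$, the claim follows.
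\end{pf}

\section{Formal neighbourhoods over a finite field}\label{sec4}

Consider a sequence $(Y_i,\om_i)$ as in \S\ref{sec3}, with $\sys(\om_i)\to\infty$. Let $C_i\subset Y_i$ be a union of $m$ rational curves, each defined over $\F_q$, with $\om_i\cdot C_i$ bounded. By Corollary~\ref{rational}, $\nu_B(\Om)$ is bounded on the components. We call a sheaf \emph{$\la$-positive} if $\nu_B\ge-\la$ for each component $B$ of the curve in question. Constants may now depend on the sequence, but not on $i$, and we often omit that index. The \emph{multiplicity} of a one dimensional sheaf is the sum of its generic lengths. For such a sheaf $\cF$ and a power $P$ of $p$, the Frobenius pullback $\cF^{(P)}$ has $P^2$ times the multiplicity of $\cF$. Since $K_Y=0$, Riemann--Roch gives
\begin{equation}\label{frob}
\chi(\cF^{(P)})=P^3\chi(\cF).
\end{equation}

\begin{lem}\label{filter}
Let $Z$ be a thickening of $C$, embedded in one of the $Y_i$ or in a product of two of them. Let $\cJ\subset I_Z$ be a $\la$-positive ideal, with $\la\ge1$. Let $\fq$ be an ideal some power of which lies in $\cJ$ at the generic points of $Z$. Then $\Oh_Z$ has a finite filtration by $\ka\la$-positive ideals, whose successive quotients are generically killed by $\fq$.
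\end{lem}

\begin{pf}
Choose $Q$ with $\fq^{[Q]}\subset\cJ$ at the generic points. Take the images of $(\cJ^a)^{[1/Q]}$ for $0\le a\le6Q$, and apply (\ref{push}) and (\ref{roots}).
\end{pf}

\begin{prop}\label{limit}
After passing to a subsequence, there is a smooth formal threefold $\fX$ over $\F_q$ with trivial canonical bundle, formal along a curve $C$ with ideal $I$, which has the following property. For each $n$, the $n$th neighbourhoods of $C\subset\fX$ and $C_i\subset Y_i$ are isomorphic for all large $i$.
\end{prop}

\begin{pf}
We first bound the arithmetic genus. For $L\equiv Qt\om$, the bundle $F^e_*L$ has about $Q^3t^3/6$ sections. By (\ref{push}), vanishing on $C$ imposes at most $\ka(1+t)Q^3$ conditions on them. So for a bounded $t$ we obtain a nonzero $\ka$-positive root ideal $\cJ\subset I_C$. By (\ref{slope}), it has no divisorial zeros once $\sys(\om)>t$.

Apply Lemma~\ref{filter} to $\cJ^{[P]}$, with $\fq=I_C$. Modulo their zero dimensional torsion, the quotients are $\ka P$-positive sheaves on $C$. Hence $P^3\chi(\Oh_C)\ge-\ka P^3+O(P^2)$, where only the error term depends on $i$. Letting $P\to\infty$ gives $\chi(\Oh_C)\ge-\ka$.

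The singularities of the $C_i$ therefore have bounded $\delta$-invariants. The bundles $\Om|_{C_i}$ have bounded slopes, so the conormal sheaves form a bounded family. For each $n$, the $n$th neighbourhoods then embed in a fixed projective space, with finitely many Hilbert polynomials. There are only finitely many such schemes over $\F_q$, and we conclude by a diagonal argument.
\end{pf}

We call $\fX$ a \emph{limit}. In the same way, $\la$-positive ideals defined over $\F_q$ have only finitely many images modulo $I^n$, since these images are generated by sections after a fixed twist. A sequence of such ideals therefore has a subsequence converging to an ideal on $\fX$, which is $\la$-positive by the Artin--Rees lemma. The same applies to $\la$-positive subsheaves of $\Sym^r\Om$, or of a jet bundle.

We let $H$ be a line bundle on $\fX$ of degree one on each component of $C$. If $C$ is connected, the order of a $\la$-positive ideal at any point is at most
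\begin{equation}\label{izumi}
\ka(1+\la+l),
\end{equation}
where $l$ is its order along any one component. Indeed, the leading term along a component is a nonzero map to $\Sym^l\Om$, and this vanishes to order at most $\ka(\la+l)$ at any point. One then passes from component to component.

The next result is the crucial one.

\begin{prop}\label{chi}
If $\cF$ is a $0$-positive coherent sheaf on a thickening of $C$ in $\fX$, then $\chi(\cF)\ge0$.
\end{prop}

\begin{pf}
Constants here may depend on $\cF$, but not on the large power $P$ of $p$. The sheaf $\cF^{(P)}$ lives on $Z=V(I^{\ka P})$. Put $t=\ka_0\sqrt P$, with $\ka_0$ to be chosen. Take a term $(Y,\om)$ of the sequence which contains $Z$ and has $\sys(\om)>t$. By Castelnuovo--Mumford regularity, there is a line bundle $A$ on $Y$ such that $\cE\otimes A$ is generated by sections for all large $Q$, where $\cE=F^e_*L^{-1}$ and $L\equiv Qt\om$. Now take a later term $(Y',\om')$ which contains $Z$ and has $\sys(\om')>t\,h^0(A)$. Define $\cE'$ on $Y'$ in the same way, and embed $Z$ diagonally in $Y\times Y'$.

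The bundle $(\cE\boxtimes\cE')^*$ has rank $Q^6$ and about $Q^6t^6/36$ sections. Both it and its dual are $\ka t$-positive. On $\fX$, the sheaf $I^a/I^{a+1}$ is $\ka a$-positive, and has multiplicity $O(a)$. Its Euler characteristic and the length of its torsion are $O(a^2)$. Twisting by $H^{\ka(a+t)}$ kills $H^1$ of its tensor product with our bundle. So the restriction of the bundle to $Z$ has at most $\ka Q^6P^2(P+t)$ sections. For suitable $\ka_0$, some nonzero section therefore vanishes on $Z$. We obtain a nonzero ideal $\cJ\subset I_Z$ which is a quotient of $\cE\boxtimes\cE'$.

The sheaf $\cJ\otimes A$ is generated by the image $\cP$ of a map
\[
H^0(\cE\otimes A)\otimes\cE'\to H^0(A)\otimes\Oh_{Y'} .
\]
The class $-c_1(\cP)$ is effective. By (\ref{slope}) it has degree at most $t\,h^0(A)$, and so it is zero. Thus the Pl\"ucker coordinates of $\cP$ are constant. Outside a subset of codimension two in $Y'$, it follows that $\cP$ is a constant subbundle, and that $\cJ$ is the pullback of an ideal on $Y$. That ideal is a quotient of a sum of copies of $\cE$, so it has no divisorial zeros. Hence
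\[
V(\cJ)\subset(\Gamma\times Y')\cup(Y\times\Gamma')
\]
for curves $\Gamma\subset Y$ and $\Gamma'\subset Y'$.

We may now apply Lemma~\ref{filter}, taking $\fq$ to be the product of the ideals of $C\times Y'$ and $Y\times C$. This filters $\cF^{(P)}$ with $\ka t$-positive quotients which are generically killed by $I^2$. Such a quotient has Euler characteristic at least $-\ka t$ times its multiplicity. By (\ref{frob}), $P^3\chi(\cF)\ge-\ka P^{5/2}$, and we let $P\to\infty$.
\end{pf}

\begin{cor}\label{vanish}
\begin{enumerate}
\item[(a)] If $\cF$ is a $0$-positive coherent sheaf on $\fX$, then $H^1(\cF\otimes H)=0$, and $\cF\otimes H^{\ka}$ is generated by sections.
\item[(b)] A one dimensional subscheme $Z$ with $\chi(\Oh_Z)=0$ is supported on a union of connected components of $C$.
\item[(c)] The number $m$ is bounded in terms of $q$ and the Betti numbers of $X$.
\end{enumerate}
\end{cor}

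\begin{pf}
(a) Suppose $H^1\ne0$ on some thickening. By duality, $\cF\otimes H$ has a nonzero quotient which is a subsheaf of finite colength in the dualizing sheaf of a subscheme $Z$. Its Euler characteristic is positive, and is also at most $-\chi(\Oh_Z)\le0$. This is absurd. Generation follows on applying the vanishing to $\fm_y\cF$, for points $y\in C$.

(b) Suppose another component $B$ meets the support. Then the union of $B$ with $V(I_Z^{[P]})$ has negative Euler characteristic for large $P$.

(c) Each normalized component has $q+1$ rational points. Hence $0\le\chi(\Oh_C)\le m-\bigl(m(q+1)-\#Y(\F_q)\bigr)$, and $\#Y(\F_q)$ is bounded by the Weil conjectures.
\end{pf}

\section{Limits of sequences of flops}\label{sec5}

We now suppose that Theorem~\ref{systolic} is false. The closed movable cone must then contain a nonzero class $M$ which is not big, since otherwise $\sys$ is bounded by compactness. Given an ample $\om$ with $\om^3=1$ on some model, we scale $M$ so that $\om^2\cdot M=1$, and put
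\[
\om_u=\om+uM,\qquad v(u)=\vol(\om_u)\qquad(u\ge0).
\]
This ray lies in the interior of the movable cone. For general $\om$ it crosses the flopping walls one at a time. Intersection numbers with $\om_u$ are computed on a model where it is nef.

\begin{lem}\label{ray}
If $N$ is pseudoeffective, $\om_u^2\cdot N$ is nondecreasing in $u$. For $u,x\ge1$ we have $\ka^{-1}x\le v(xu)/v(u)\le\ka x^2$, with $\ka$ an absolute constant.
\end{lem}

\begin{pf}
For the first claim, we may take $N$ to be a prime divisor and approximate $M$ by a big movable class. On a common resolution, the nef representative of a sum of two movable classes exceeds the sum of their nef representatives by an effective exceptional divisor. We then compare volumes on the strict transform of $N$.

Hence $v'=3\om_u^2\cdot M$ is nondecreasing, and $v\ge1+3u$. By the Hodge index inequalities, the derivative of $\vol(M+s\om)$ is at most $3(1+s)^2$. Since $\vol(M)=0$, we get $v(u)\le\ka(1+u)^2$. For $u\ge1$, convexity shows that $u\,\om_u^2\cdot M/v(u)$ lies in $[\frac14,1]$. Applying the same two estimates to the ray starting from $\om_u$ gives the second claim.
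\end{pf}

Choose rays with $\sys(\om_i)\to\infty$, and numbers $u_i\to\infty$. For $s\in\R$, let $\al_s$ be the multiple of $\om_i+2^su_iM_i$ with volume one. If $u_i$ grows slowly enough, Lemma~\ref{ray} shows that $\sys(\al_s)\to\infty$, uniformly for bounded $s$. We call any sequence of rays and numbers $u_i\to\infty$ with this last property \emph{admissible}. For $s_-<s<s_+$, the lemma also gives
\begin{equation}\label{hyp}
\al_s=a\al_{s_-}+b\al_{s_+},\qquad0<a\le\ka2^{(s_--s)/3},\quad0<b\le\ka2^{(s-s_+)/3}.
\end{equation}

By Corollary~\ref{rational}(b), each wall in a bounded range of $s$ flops at most $\ka$ curves. After one fixed enlargement of $q$, all of these are defined over $\F_q$. Curves on a smooth threefold correspond to the divisorial valuations of discrepancy one. We use this to identify the curves on different models.

By (\ref{wilson}), the function $c_2\cdot\om_u$ is concave. Where a curve $B$ is flopped, its slope drops by at least $2|M\cdot B|$. Proposition~\ref{c2} therefore gives $u|M\cdot B|\le\ka v(u)^{1/3}$ at that wall. The degree $\om_u\cdot B$ is concave in $u$ until $B$ is flopped, and is zero then. So the curves flopped in a bounded range of $s$ have bounded degree throughout that range. By Corollary~\ref{vanish}(c), their number has a bound independent of the range, for large $i$. After passing to a subsequence, there is a fixed set of $m$ curves, each flopped at some bounded value of $s$, which accounts for all flops at bounded values of $s$.

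\begin{prop}\label{contract}
Consider a sequence of walls at bounded values $s_i$. Let $T$ be a connected union of the above curves which contains a curve $B$ flopped at the wall, and suppose $\al_{s_i}\cdot T\to0$. Then a limit $\fT$ of the formal neighbourhoods of $T$ is a small resolution of an isolated double point.
\end{prop}

\begin{pf}
We replace $\al_{s_i}$ by a nearby ample class $\om$.

\emph{Step 1. Functions exist.} Let $Z\subset\fT$ be a purely one dimensional subscheme whose ideal has order $l$ along $B$, and put $Z'=V(I_Z^{[P]})$. For $L\equiv Qt\om$, the bundle $F^e_*L$ is $\ka$-positive. Twist it by $H^\ka$ and use Corollary~\ref{vanish}(a). As $\om\cdot T\to0$, its restriction to $Z'$ has at most $Q^3(P^3\chi(\Oh_Z)+O(P^2))$ sections for large $i$. If $Q^3t^3/6$ exceeds this, we get an effective $D\equiv t\om$ with $\mult_BD\ge Pl$. By Corollary~\ref{rational}(c), letting $P\to\infty$ gives
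\[
\chi(\Oh_Z)\ge l^3/\ka .
\]
With Corollary~\ref{vanish}(b), this shows that $\chi(\Oh_Z)>0$ for all nonempty $Z$. By duality, $H^1(\Oh_Z)=0$ for all $Z$. So $H^1$ vanishes for every coherent sheaf on $\fT$ which is generated by sections.

Suppose that $H^0(\Oh_\fT)=k$. Given $l$, choose $n$ so that every section of $\Oh/I^n$ is constant modulo $I^l$. The sections of $I^l/I^n$ generate the ideal of a subscheme $Z$. It has $h^0(\Oh_Z)=1$ and order at least $l$, which is impossible for large $l$. So some nonzero function vanishes on $T$.

\emph{Step 2. Surfaces are negative definite.} Let $S$ be an irreducible formal surface on which some nonzero function $g$ vanishes, and let $\wS$ be a resolution. We claim that the compact curves on $\wS$ have negative definite intersection form. If not, they support a nonzero effective nef divisor $\delta$. Comparing $N\delta$ with its image in $S$ shows that $\chi(\Oh_{N\delta})$ is bounded below. Hence $\delta^2=0$ and $K_{\wS}\cdot\delta\le0$.

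Suppose first that $K_{\wS}\cdot\delta=0$. The divisor of $g$ has degree zero on $\delta$, so $S\cdot\delta\le0$. By adjunction, the conductor of $S$ has no noncompact component. Since $H^1(\Oh_S)=0$, it follows that $H^1(\Oh_{\wS})$ has finite dimension $h$. Thus $h^0(\Oh_{n\delta})=h$ for all large $n$. Over $\overline\F_p$, the bundle $\Oh_{n\delta}(-N\delta)$ is trivial for some $N>0$ (compare \cite{Ar}). This gives $h^0(\Oh_{(N+n)\delta})\ge h+1$, a contradiction.

Suppose next that $K_{\wS}\cdot\delta<0$. Contracting $(-1)$-curves shows that $\wS$ is a fibration over $k[[z]]$ with generic fibre $\Gamma\cong\PP^1$. We take $\delta$ to be its special fibre, and put $a=-\nu_\Gamma(\Om)\ge2$. Pass to limits on $\fT$ of the sheaves $\cK$ and $\cJ_1$ in Remark~\ref{stages}. As $\om\cdot T\to0$, the limit $\cJ_1$ is $\ka$-positive, with $\ka$ independent of $Q_1$. So $\nu_\Gamma(\cJ_1)$ is bounded below independently of $Q_1$. By (\ref{push}), $\nu_\Gamma(\cK)\ge-6a>-ra$.

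After blowing up, the quotient $\Oh_\Gamma(-a)$ of $\Om$ defines a map $\phi\colon\wS\to\PP(\Om)$. The sheaf $\cK$ vanishes on its image $S'$. Let $\Si_N$ be the image of $N\delta$. Then
\[
-\zeta\cdot\Si_N=aN+O(1),\qquad\chi(\Oh_{\Si_N})\le N+O(1).
\]
Let $\fc\subset\phi_*\Oh_{\wS}$ be the saturation with respect to $z$ of the conductor of $S'$. For large $N$, the ideal of $\Si_N$ in $S'$, divided by $z^N$, lies between $\fc$ and $\phi_*\Oh_{\wS}$. The quotient of these two fixed sheaves is finite over $k[[z]]$. So the ideals of the $\Si_N$ are $\pi$-generated in a degree independent of $N$. Each $\Si_N$ embeds in $\PP(\Om_{Y_i})$ for large $i$, and for large $N$ this contradicts Lemma~\ref{thick}.

\emph{Step 3. The contraction.} Let $\fa$ be the ideal generated by all functions vanishing on $T$. Since $H^1(\fa)=0$, the only functions on $V(\fa)$ are the constants. Suppose $V(\fa)$ has a component which is a noncompact curve or a surface. By Step 2 and the contractibility of negative definite configurations, this component carries a nonzero function which vanishes on its conductor, on $T$ and on the other components. A $p$-power of that function extends to $V(\fa)$, which is a contradiction.

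So $\fa$ is an open ideal. By Grothendieck's existence theorem, $\fT$ is the completion of a scheme which is projective over the complete local ring $H^0(\Oh_\fT)$. The generic fibre is not a curve, since $K=0$ and $H^1(\Oh)=0$. There is no exceptional divisor, by Step 2. Now apply Lemma~\ref{double}.
\end{pf}

The base ideal $\fc$ of $H^{-1}$ on $\fT$ is open, and becomes ample on its blowup. So $H^1(T_\fT\otimes\fc^n/\fc^{n+1})=0$ for large $n$. It follows that, for large $i$, the formal neighbourhood of $T$ in $Y_i$ is isomorphic to $\fT$, by an isomorphism agreeing with the given one to any prescribed order. Thus the flops converge along with the formal neighbourhoods.

Moreover, the number of walls in a bounded range of $s$ is bounded. Otherwise the limit would contain infinitely many consecutive flops at one value of $s$, over a single contraction as in Proposition~\ref{contract}. A line cannot return to a relative nef cone which it has left. We would therefore get infinitely many small resolutions of one singularity, contrary to finiteness of models.

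Passing to a subsequence once more, we obtain what we shall call a \emph{chain}. It consists of limits $\fX_s$, for $s\in\R$, each formal along a curve with $m$ components. They change by finitely many flops in any bounded interval, and several flops may occur at the same $s$. We retain the limits of the classes $\al_s$, recording only their degrees on the curves. The class $\al_s$ is nef on $\fX_s$, and (\ref{hyp}) holds. After rescaling, we continue to write $\om_u$ and $M$ for the limiting line of classes and its direction, with $u=2^s$.

A translate of a chain is a chain. By a diagonal argument with admissible sequences, every sequence of chains has a convergent subsequence. This means that, over a bounded interval and to any finite order, the formal threefolds and flops eventually coincide, while the walls and classes converge. Curves whose flops recede to infinity are lost in this process. We fix a chain with $m$ minimal, so that this cannot happen. Its translates and their limits then form a compact family. Any quantity determined by the flops in an interval of given length is bounded on this family. This applies in particular to the constants in (\ref{izumi}) and Corollary~\ref{vanish}(a).

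Call a flop \emph{active} if $M$ has nonzero degree on one of its curves. Every chain has an active flop. Indeed, the change in $c_2$ under a flop is a cycle on the flopping curves which depends only on their formal neighbourhood; see the proof of the flop formula in \cite{W2}. If no flop were active, we would get $c_2\cdot\al_0=a\,c_2\cdot\al_{-s}+b\,c_2\cdot\al_s$ in the limit. For large $s$ this contradicts Proposition~\ref{c2} and (\ref{hyp}).

Flops preserve the connected components of the curve. If one component has no active flop in some limit of translates, we pass to that limit and discard the component. After finitely many steps we find a component which has an active flop in every limit of translates. We keep only this one, and so \emph{assume from now on that the curve is connected}.

Write $A_s$ for the pullback of $\al_s$ from $\fX_s$ to a common blowup. At a wall, the two pullbacks of $M$ differ by an effective divisor $G_*$, and $-G_*$ is nef over the contraction. For $s_-<s<s_+$ we have
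\begin{equation}\label{G}
A_s=aA_{s_-}+bA_{s_+}+G,
\end{equation}
where $G$ is a positive combination of the $G_*$ for the walls in between. The divisor $-G$ is nef over $\fX_s$. By the negativity lemma, the support of $G$ is the full inverse image of its image in $\fX_s$.

\begin{lem}\label{surface}
In any limit of translates of our chain, let $S\subset\fX_0$ be an irreducible formal surface. Then for some $s$, the strict transform of $S$ in $\fX_s$ contains a curve $B$ with $\al_s\cdot B>0$.
\end{lem}

\begin{pf}
We first show that, for $s=0$ and $|s_\pm|$ large, the image of $G$ is the whole curve. It is nonempty, since some flop is active. Suppose that a component $B$ never lies in it. Then $B$ takes part in no active flop, so $\om_u\cdot B$ is concave and nonnegative for all $u>0$. It vanishes where $B$ is flopped, and hence everywhere. By connectedness we may choose such a $B$ which meets the image of $G$. Then (\ref{G}) gives $\al_0\cdot B>0$, a contradiction.

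Now suppose that the lemma fails for $S$. Then $M$ has degree zero on all curves of $S$, on both sides of each wall. So the restriction of $G_*$ to a resolution of $S$ is numerically trivial. It is supported on curves which are contracted to points, by Proposition~\ref{contract}, and so it is zero. Hence $S$ is disjoint from the image of $G$, which is impossible.
\end{pf}

\section{Proof of the systolic inequality}\label{sec6}

We construct ideals on the $\fX_s$ whose orders are bounded, but whose multiplicities grow exponentially with $s$. In a limit they will cut out a surface contradicting Lemma~\ref{surface}. Constants in this section do not depend on $s$ unless we say so. After a translation, there is a curve $B_0$ with $\al_0\cdot B_0>0$.

\paragraph{The ideals} By Corollary~\ref{vanish}(a), there is an ample line bundle $L_0$ on $\fX_0$ which is generated by two sections. Put $L=L_0^2$ and $V=H^0(I^nL)$. The base ideal $\fa_0$ of $V$ is open. Otherwise $V$ would vanish on a formal arc not contained in $C$. The restriction of $H^0(L)$ to this arc would then have finite rank. By the base point free pencil trick, so would that of every $H^0(L_0^j)$. But for large $j$ this restriction is surjective, again by Corollary~\ref{vanish}(a).

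Let $n'\ge n$ be the order of $\fa_0$ along $B_0$. Let $\fa_s$ be the base ideal of $V$ on $\fX_s$, viewed as a space of sections of the transform of $L$. We put
\[
\tau_s(j)=(\fa_s^{\,j})^{[1/Q]} .
\]
Fix $l\ge1$ and a bounded interval of values of $s$. Take $n$ large, and then $Q$ large. For $0\le j\le(l+2)Q/n'$ we have the following properties.
\begin{enumerate}
\item[(1)] $\tau_s(j)\otimes H_s^\la$ is generated by sections, for a constant $\la$ which is independent of $l$ and of the interval.
\item[(2)] $\tau_s(j)$ has order at most $\ka l$ at every point.
\item[(3)] $I\,\tau_s(j)\subset\tau_s(j+1)\subset\tau_s(j)$.
\item[(4)] On a fixed common blowup of $\fX_s$ and $\fX_{s'}$, we have $\tau_s(j)\,\Oh(-F)\subset\tau_{s'}(j)\Oh$, and similarly with $s$ and $s'$ exchanged. Here $F$ is an effective exceptional divisor, bounded in terms of $|s-s'|$.
\end{enumerate}
Indeed, $\tau_s(j)$ is a quotient of a sum of copies of $F^e_*L^{-j}$, and $j/Q$ is as small as we please. So (\ref{push}) and Corollary~\ref{vanish}(a) show that $F^e_*L^{-j}\otimes H_s^\la$ is generated by sections. This proves (1). The order of $\fa_s$ along $B_0$ differs from $n'$ by an amount bounded on the interval. So $\tau_s(j)$ has order at most $l+3$ along $B_0$, and (2) follows from (\ref{izumi}). Property (3) follows from (\ref{roots}), once $I^{[Q]}\subset\fa_s$. For (4), the generators in (1) are traces of products of sections of line bundles. The same expressions define sections of $\tau_{s'}(j)$ twisted by the transform of $H_s^\la$.

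\paragraph{Convexity} Let $\mu_B$ denote the Samuel multiplicity at the generic point of $B$. Let $D_s$ be the divisor of $\tau_s(j)$ on a common blowup, and put
\[
d(s,j)=\sum_B(\al_s\cdot B)\,\mu_B(\tau_s(j))=-A_s\cdot D_s^2 .
\]
Triple products make sense as long as one factor is exceptional. We claim that, in the notation of (\ref{hyp}),
\begin{equation}\label{convex}
d(s,j)\le a\,d(s_-,j)+b\,d(s_+,j)+\ka l,
\end{equation}
where $\ka$ depends only on $s_+-s_-$.

By (2), a triple product with just one factor $D_s$ or $D_{s_\pm}$, the other two coming from the fixed common blowup, is $O(l)$. By (1), the class $N_s=\la H_s-D_s$ is nef. So $G\cdot N_s^2\ge0$, which gives $-G\cdot D_s^2\le\ka l$. By (4), $-F\le D_s-D_{s_\pm}\le F$, and therefore
\[
|A_{s_\pm}\cdot(D_s^2-D_{s_\pm}^2)|\le A_{s_\pm}\cdot F\cdot(N_s+N_{s_\pm}+\la H_s+\la H_{s_\pm})\le\ka l .
\]
Intersecting (\ref{G}) with $-D_s^2$ proves the claim.

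\paragraph{Growth} Choose $h$ so that $a,b\le\frac14$ whenever $s_\pm=s\pm h$. Let $d_0$ be a large constant, and let $j_0$ be the least $j$ with $d(0,j)\ge d_0$. The multiplicity along $B_0$ is at least the square of the order. So $j_0$ lies in the permitted range, with $l=\ka\sqrt{d_0}$. By (3), each $\sqrt{\mu_B}$ increases by at most one when $j$ does. Hence $d(0,j_0)\le2d_0$. We fix $d_0$ so large that the error term in (\ref{convex}), for $s_\pm=s\pm h$, is at most $d_0/8$.

Then one of $d(\pm h,j_0)$ exceeds $d(0,j_0)$. By (\ref{convex}), $d$ at least doubles at each further step of length $h$ in that direction. We carry out the construction for longer and longer intervals. After passing to a subsequence, the direction is always the same. The two cases are symmetric, and we take it to be the positive one. Thus we have multiples $s_*\to\infty$ of $h$ with $d(s_*,j_0)\to\infty$.

By (3), for each large $N$ there is eventually some $j_N\le j_0$ with
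\[
N\le\max_B\mu_B(\tau_{s_*}(j_N))\le2N .
\]
We have $d(s_*,j_N)\le\ka N$ and $d(0,j_N)\le2d_0$. The maximum principle for (\ref{convex}) gives
\begin{equation}\label{decay}
d(s_*+s,j_N)\le\ka\,(2^{s/h}N+d_0)\qquad(-s_*\le s\le0),
\end{equation}
first for multiples of $h$, and then for all $s$.

\paragraph{The surface} We translate by $s_*$ and pass to a limit chain. By (1) and (2), we may assume that $\tau_{s_*+s}(j_0)$ and $\tau_{s_*+s}(j_N)$ converge to nonzero ideals $\cI_s\subset\cI_s^N$. These are $\ka$-positive, and still satisfy (2) and (4). For some curve $B$ and infinitely many $N$, we have $\mu_B(\cI_0^N)\ge N$.

At the generic point of $B$, write $\cI_0=g\fq$ with $\fq$ of finite colength, and take a general $g'\in\fq$. The multiplicity of $\cI_0^N$ is at most the sum of its orders on the branches of $gg'=0$, counted with their multiplicities. On the branches of $g'=0$ these orders are bounded. So there is a surface $S\subset V(\cI_0)$ such that, for infinitely many $N$, the ideal $\cI_0^N$ has order at least $N/\ka$ along some compact curve of a resolution $\wS$. From here on, constants may depend on $S$.

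The ideals $\cI_0^N$ are $\ka$-positive. So the compact part of the divisor of $\cI_0^N$ on $\wS$ has degree at most $\ka$ on each compact curve. By connectedness, all its coefficients are at least $N/\ka$ for large $N$. Hence $w(\cI_0^N)\ge N/\ka$ for every divisorial valuation $w$ of $S$ centred on the compact curves. This is also true if $\cI_0^N$ vanishes on $S$.

Let $s<0$, and let $B'$ be a curve on the strict transform $S_s\subset\fX_s$. By (4), $S_s\subset V(\cI_s)$, so $S_s$ has bounded multiplicity. Let $w$ be a branch of $S_s$ along $B'$. Again by (4), $w(\cI_s^N)\ge N/\ka-O(1)$, where only the error term depends on $s$. It follows that $\mu_{B'}(\cI_s^N)\ge N/\ka-O(1)$. Comparing with (\ref{decay}) and letting $N\to\infty$, we obtain
\[
\al_s\cdot B'\le\ka\,2^{s/h}\qquad\text{for every curve }B'\subset S_s .
\]

Finally we let $s\to-\infty$. Each $S_s$ is a component of a divisor of bounded multiplicity in $|H_s^\ka|$, so the ideals $\Oh(-S_s)$ are $\ka$-positive. They therefore converge, along a subsequence of translates, to nonzero divisors on the models of a further limit chain. These divisors correspond under the flops, and all their curves have degree zero. This contradicts Lemma~\ref{surface}, and Theorem~\ref{systolic} is proved.

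\section{An application to the cone conjecture}\label{sec7}

We use the following result of Looijenga \cite[4.1 and 4.14]{Lo}. Let a group of lattice automorphisms preserve an open convex cone which contains no line. Denote by $\mathcal C^+$ the convex hull of the rational points in the closure of the cone. Then the following are equivalent:
\begin{enumerate}
\item[(A)] the extreme points of the convex hull of the lattice points in the open cone form finitely many orbits;
\item[(B)] the translates of some rational polyhedral cone in $\mathcal C^+$ cover the open cone;
\item[(C)] there is a rational polyhedral fundamental domain in $\mathcal C^+$.
\end{enumerate}

Write $D=D_++\sum e_jE_j$ for the decomposition of a big class into its movable and fixed parts, and $\rho$ for the Picard number. An extremal divisorial contraction of a minimal model, with exceptional divisor $E$, has an integral class $\ell$ of contracted curves which cover $E$. By bend and break on a resolution of $E$, we may assume $-4\le E\cdot\ell<0$. Every other prime divisor is nonnegative on $\ell$.

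\begin{lem}\label{denom}
There is an integer $d$, depending only on $\rho$, such that $de_j\in\Z$ for every big integral class $D$ on $X$ or on $X_0$.
\end{lem}

\begin{pf}
On a suitable minimal model, $D_+$ is pulled back from a $\Q$-factorial threefold $\Ybar$, by a morphism whose exceptional divisors are the $E_j$. The $E_j$-minimal model program over $\Ybar$ ends by contracting $E_j$. This gives a class $\ell_j$ as above, with $D_+\cdot\ell_j=0$.

The integer matrix $(-E_i\cdot\ell_j)$ is nonpositive off the diagonal. An ample class, written as a negative combination of the $E_i$ modulo classes from $\Ybar$, gives a positive vector with positive image. The determinant of such a matrix is positive, and is at most the product of the diagonal entries. So it is at most $4^\rho$, and the lemma follows by Cramer's rule.
\end{pf}

\begin{prop}\label{midpoint}
If $D$ is a big integral class on $X$ of sufficiently large volume, there is a nonzero integral class $N$ such that both $D+N$ and $D-N$ are big.
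\end{prop}

\begin{pf}
Put $v=\vol(D)$. By Lemma~\ref{good}, there is a good model on which $D_+$ is nef. We first work on its special fibre. Choose $\gamma$ so that $D_+$ is the centroid of the section $\{\gamma=1\}$ of the pseudoeffective cone. Such a $\gamma$ is found by minimizing the Lebesgue measure of the part $\{\gamma\le1\}$ of the cone, subject to $\gamma(D_+)=1$. By the standard property of centroids, $\rho D_+-x$ is pseudoeffective for each $x$ in the section.

The class $\om$ of Lemma~\ref{dual} has $\om^3\ge v$. By Theorem~\ref{systolic}, there is a nonzero pseudoeffective integral class $N_0$ with $\gamma(N_0)\le\ka v^{-1/3}$. So $\varepsilon D_+-N_0$ is pseudoeffective, where $\varepsilon=\ka v^{-1/3}$. Put $D'=(D_+-N_0)_+$. Then $D_+-D'$ is nonzero and pseudoeffective, and
\[
\vol(D')\ge(1-\varepsilon)^3v,\qquad D_+^2\cdot D'\le v .
\]

The class $D'$ is nef after flops of the good model, so these inequalities hold on $X$ too. We apply the Hodge index and Diskant inequalities \cite[Theorem F]{BFJ} on a common resolution. They show that $D_+-(1-\varepsilon')D'$ and $D'-(1-\varepsilon')D_+$ are pseudoeffective on $X$, where $\varepsilon'\to0$ as $v\to\infty$. By Lemma~\ref{denom}, $N=d^2(D_+-D')$ is integral, and for large $v$ it has the required property.
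\end{pf}

\paragraph{Proof of Theorem~\ref{main}} We first verify (A) for the action of $\Bir(X)$ on the big cone. Let $D$ be an extreme point. Its volume is bounded, by Proposition~\ref{midpoint}. Also each $e_j<1$, since otherwise $D\pm E_j$ are both big.

By effective base point freeness, the ample models of the integral classes $dD_+$ form a bounded family. By noetherian induction, so do suitable crepant resolutions $X'$ of them. So these have polarizations $A$ with $A^3$ and $A^2\cdot D_+$ bounded. The $X'$ are minimal models of $X$, and so all have the same polarized Hodge structure on $H^3$. By \cite[Theorem 4.2]{Sz}, there are only finitely many pairs $(X',A)$ up to isomorphism. Each carries only finitely many possible classes $D_+$, and each of these gives only finitely many classes $D$. This proves (A).

So the translates of a cone $\Pi$, generated by pseudoeffective integral classes $D_1,\dots,D_n$, cover the big cone. The closed movable cone is cut out of the pseudoeffective cone by the conditions $\ell\ge0$, for all the classes $\ell$ described above. The integer vectors $(D_i\cdot\ell)_i$ are bounded below, because $D_i\cdot\ell\ge-4\,H^2\cdot D_i$ for a fixed polarization $H$ of $X$. By Dickson's lemma, finitely many of these conditions imply the rest on $\Pi$. The movable part of $\Pi$ is therefore rational polyhedral, and (B) holds for the movable cone. This proves (a), for our chosen deformation and hence, by \cite{Lu}, for the original $X$.

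Now let $\Pi$ be a fundamental domain as in (a), generated by integral classes $M_1,\dots,M_n$. Let $D$ be big and movable. By (\ref{wilson}), the number $c_2(X')\cdot D$ is minimized, over all marked minimal models $X'$, exactly by those on which $D$ is nef. This minimum is nonnegative, by Miyaoka's theorem \cite{Mi}. So the vectors $(c_2(X')\cdot M_i)_i$ have nonnegative integer entries. For chambers which meet the interior of $\Pi$, these vectors are pairwise incomparable. By Dickson's lemma again, there are only finitely many such chambers. Every chamber is a translate of one of them, which proves (b).

These chambers divide $\Pi$ into rational polyhedral cones, namely the domains of linearity of $\min_{X'}c_2(X')$. Take those pieces whose chamber is a translate of $\Nef(X)$, and move each of them into $\Nef(X)$. A birational automorphism which preserves $\Nef(X)$ is biregular. So the translates of these pieces under $\Aut(X)$ cover the ample cone. This is (B) for the ample cone, and (c) follows.\hfill$\Box$

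\begin{rem}
Three questions are left open. When $e(X)=0$ we lose the lower bound in Proposition~\ref{c2}, and with it the supply of flops. We do not know whether (N) holds for every rigid Calabi--Yau threefold, although the weak ordinarity conjecture predicts that it does. Finally, Kawamata's form of the conjecture \cite{Kaw} uses the effective parts of the cones in place of $\Mov^+$ and $\Nef^+$. To deduce it from Theorem~\ref{main}, one needs to know that rational classes on their boundaries are effective, which we have not proved.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Ar} M. Artin, Some numerical criteria for contractability of curves on algebraic surfaces, Amer. J. Math. 84 (1962).
\bibitem{BK} F. Bernasconi and J. Koll\'ar, Vanishing theorems for threefolds in characteristic $p>5$, arXiv:2012.08343.
\bibitem{Bi} C. Birkar, Existence of flips and minimal models for 3-folds in char $p$, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
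\bibitem{BW} C. Birkar and J. Waldron, Existence of Mori fibre spaces for 3-folds in char $p$, Adv. Math. 313 (2017).
\bibitem{BMS} M. Blickle, M. Musta\c t\u a and K. Smith, Discreteness and rationality of $F$-thresholds, Michigan Math. J. 57 (2008).
\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, Differentiability of volumes of divisors and a problem of Teissier, J. Algebraic Geom. 18 (2009).
\bibitem{CO} S. Cantat and K. Oguiso, Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups, Amer. J. Math. 137 (2015).
\bibitem{De} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in: Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem{GM} A. Grassi and D. Morrison, Automorphisms and the K\"ahler cone of certain Calabi--Yau manifolds, Duke Math. J. 71 (1993).
\bibitem{HX} C. Hacon and C. Xu, On the three dimensional minimal model program in positive characteristic, J. Amer. Math. Soc. 28 (2015).
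\bibitem{Kaw} Y. Kawamata, On the cone of divisors of Calabi--Yau fiber spaces, Internat. J. Math. 8 (1997).
\bibitem{Ko} J. Koll\'ar, Flops, Nagoya Math. J. 113 (1989).
\bibitem{La} A. Langer, Generic positivity and foliations in positive characteristic, Adv. Math. 277 (2015).
\bibitem{LP} V. Lazi\'c and Th. Peternell, On the cone conjecture for Calabi--Yau manifolds with Picard number two, Math. Res. Lett. 20 (2013).
\bibitem{Lo} E. Looijenga, Discrete automorphism groups of convex cones of finite type, Compositio Math. 150 (2014).
\bibitem{Lu} W. Lutz, The Morrison cone conjecture under deformation, arXiv:2410.05949.
\bibitem{Mi} Y. Miyaoka, The Chern classes and Kodaira dimension of a minimal variety, in: Algebraic geometry, Sendai 1985, North-Holland, 1987.
\bibitem{Mor} D. Morrison, Compactifications of moduli spaces inspired by mirror symmetry, Ast\'erisque 218 (1993); Beyond the K\"ahler cone, Israel Math. Conf. Proc. 9 (1996).
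\bibitem{Og} A. Ogus, On the Hasse locus of a Calabi--Yau family, Math. Res. Lett. 8 (2001).
\bibitem{PZ} Zs. Patakfalvi and M. Zdanowicz, Ordinary varieties with trivial canonical bundle are not uniruled, arXiv:2006.04692.
\bibitem{Sz} B. Szendr\H oi, Some finiteness results for Calabi--Yau threefolds, J. London Math. Soc. 60 (1999).
\bibitem{W1} P.M.H. Wilson, The K\"ahler cone on Calabi--Yau threefolds, Invent. Math. 107 (1992); Erratum, 114 (1993).
\bibitem{W2} P.M.H. Wilson, Flops, Type~III contractions and Gromov--Witten invariants on Calabi--Yau threefolds, arXiv preprint, July 1997.
\bibitem{RC} On the cone conjecture and boundedness of rationally connected pairs, arXiv:2612.18546.
\end{thebibliography}

\noindent Mathematics Subject Classification (2020): 14J32, 14E30, 14G17, 14B20, 14N35

\end{document}
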